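\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{times,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\E}{\mathbb{E}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\fac}[1]{\|#1\|_{\mathrm{fac}}}

\title{Random $k$-XOR Formulas Are Hard for Bounded-Depth Frege}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider bounded-depth Frege refutations of random constraint satisfaction problems with constant arity and a linear number of constraints. For general constant depth, the best published lower bound in this setting is slightly superlinear [Gryaznov and Talebanfard~'24]. We prove that for every $\Delta>1$ and every large enough constant~$k$, a random system of $\Delta n$ parity equations with $k$ variables each asymptotically almost surely requires refutations of size $\exp(n^{\Omega(1)})$ at every constant depth. This holds for all right-hand sides simultaneously. The proof uses no switching lemma. Instead, we approximate bounded-depth formulas by low-degree polynomials in the norm given by the pseudo-expectation of [Grigoriev~'01] and [Schoenebeck~'08]. The densities we can handle are polynomial in~$k$, and the corresponding question for random $k$-CNF formulas remains open.
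\end{abstract}

\section{Introduction}

Proof complexity asks which unsatisfiable formulas have short refutations in a given proof system. Once some hard formulas have been found, the next question is whether a formula chosen at random is also hard. The answer has long been known to be yes for resolution~\cite{CS88}, polynomial calculus~\cite{AR03}, and sum-of-squares~\cite{Gri01,Sch08}. In this paper we study the question for bounded-depth Frege.

\subsection{Bounded-Depth Frege}

A bounded-depth Frege proof is a propositional proof whose lines are formulas of constant depth with unbounded fan-in. Ajtai~\cite{Ajt94} showed that the pigeonhole principle requires such proofs of superpolynomial size, and the bound was made exponential in~\cite{KPW95,PBI93}. There are also strong lower bounds for Tseitin formulas~\cite{Ben02,PRST16,Has21}, recently even in the presence of modular counting gates~\cite{Exp26}, and for perfect matching formulas over random regular graphs~\cite{AR22}.

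These formulas are only barely unsatisfiable. In a Tseitin formula over a connected graph, for instance, all equations but one can be satisfied. One can therefore fix all but a vanishing fraction of the variables and still have a hard formula left, which is what an application of the switching lemma requires.

\subsection{Random Formulas}

Sufficiently overconstrained random formulas of constant width behave very differently. Every assignment falsifies a constant fraction of the constraints, and every restriction of almost all variables falsifies some constraint outright. We refer to~\cite{GT24} for a discussion of this obstacle.

The two standard models are random $k$-CNF formulas and random $k$-XOR formulas, the latter encoding random systems of linear equations modulo~$2$. Every clause is implied by a parity equation over the same variables, and lower bounds for the first model are often proved by way of the second. To our knowledge, no superpolynomial bounded-depth Frege lower bound has been published for either model when $k$ is constant.

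There are several partial results. Alekhnovich~\cite{Ale11} proved exponential lower bounds for random $3$-CNF formulas when the lines are DNF formulas with terms of width roughly $\sqrt{\log n}$. For arbitrary constant depth~$d$, Gryaznov and Talebanfard~\cite{GT24} obtained the bound $\Omega(n^{1+2^{-O(d)}})$, arguing via the underlying parity equations. Conneryd~\cite{Con26}, using a degree-size relation of Pang~\cite{Pan26}, proved a superpolynomial bound for random CNF formulas of logarithmic width at depth~$2$, with modular gates allowed. Khaniki~\cite{Kha22} proved lower bounds for Nisan--Wigderson generators whose base functions are hard for depth-$2$ circuits, and so have growing arity.

\subsection{Our Results}

We settle the question for random $k$-XOR formulas of large constant arity.

\begin{theorem}\label{th:main}
There are absolute constants $\epsilon_0>0$ and $k_0$ for which the following holds. Fix $k\ge k_0$, $1<\Delta\le k^{\epsilon_0}$, a depth~$d$, and a Frege system. Choose $\Delta n$ sets of $k$ out of $n$ variables uniformly and independently. Then for some constant $\epsilon>0$, asymptotically almost surely no system of parity equations with these sets as left-hand sides has a depth-$d$ refutation of size at most $2^{n^\epsilon}$.
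\end{theorem}

Let us point out two consequences.
\begin{enumerate}
\item For random right-hand sides the system is asymptotically almost surely unsatisfiable, and by Hoeffding's inequality no assignment satisfies more than a $1/2+1/\sqrt\Delta$ fraction of the equations. The lower bound thus applies to parity systems that are almost as far from satisfiable as possible.
\item Since the bound holds for all right-hand sides, a random sparse linear map from $n$ to $\Delta n$ bits is a hard generator for bounded-depth Frege in the sense of~\cite{ABRW04}, in the direct encoding.
\end{enumerate}
Theorem~\ref{th:main} does \emph{not} give a lower bound for random $k$-CNF formulas, which become unsatisfiable only at a density exponential in~$k$. We have not tried to optimize the constants, and our $k_0$ is very large.

Our proof establishes an analogue of the theorem of Linial, Mansour, and Nisan~\cite{LMN93} that bounded-depth circuits are close in $L_2$ to polynomials of low degree. Such theorems are known for some non-product distributions~\cite{CGMV26,FYYZ26}. In our case there is no distribution at all, only the pseudo-expectation of~\cite{Gri01,Sch08}. We show that it suffices to have an operator that suppresses high degrees and almost commutes with multiplication. We then build this operator from a recursive majority decoder for the equations.

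Several ingredients are borrowed. Controlling an operator on monomials through a small closed set attached to each monomial is the technique of Alekhnovich and Razborov~\cite{AR03}, developed further by Mik\v{s}a and Nordstr\"om~\cite{MN15}. Closure under short paths is used in~\cite{CRN+23}. Proving decay by conjugating with an exponential weight goes back to Combes and Thomas~\cite{CT73}, and our factorization norm is the Haagerup norm from the theory of Schur multipliers (see~\cite{Pis03}). The rational approximation of disjunction is standard (see~\cite{BRS95}), and the decoder is in the spirit of Gallager's~\cite{Gal62}. For circuits, a different way of avoiding the switching lemma at all depths was recently presented by Korten~\cite{Kor26}.

\subsection{Organization of This Paper}

Section~\ref{sec:prelim} contains the preliminaries. In Section~\ref{sec:method} we show that the operators just described, which we call dampings, imply Frege lower bounds. We construct dampings in Section~\ref{sec:construct} and apply the results to random formulas in Section~\ref{sec:appl}. Section~\ref{sec:concl} lists some open problems.

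\section{Preliminaries}\label{sec:prelim}

Logarithms are binary unless a base is shown, and $n$ is always assumed to be large compared to all constants.

Formulas are built from variables and the constants $0,1$ using $\neg$ and binary~$\lor$. The \emph{disjuncts} of a formula are obtained by splitting repeatedly at a top connective~$\lor$, so a formula that is not a disjunction is its own only disjunct. Variables and constants have \emph{depth}~$0$, negation preserves depth, and a disjunction has depth one more than its deepest disjunct. A \emph{Frege system} is a finite, sound, and implicationally complete set of rule schemes. A \emph{refutation} of a set of clauses is a derivation of~$0$ from them. Its \emph{size} is the number of distinct subformulas in it, and its depth is the largest depth of a line. An equation over $k$ variables is encoded by the $2^{k-1}$ clauses excluding its falsifying assignments.

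Consider a system of parity equations over at most $n$ variables. We identify sets of variables with vectors over $\mathbb F_2$, and we write $i\in c$ if variable~$i$ occurs in equation~$c$. For a set $\tau$ of equations, $\partial\tau$ is the sum of their left-hand sides and $\beta(\tau)$ the sum of their right-hand sides. The system is \emph{expanding} if $|\partial\tau|\ge|\tau|$ whenever $|\tau|\le n^{1/11}$.

Let us recall the construction of~\cite{Gri01,Sch08} for an expanding system. Two sets $S,S'$ of at most $n^{1/15}$ variables are \emph{equivalent} if $S+S'=\partial\tau$ for some $\tau$ with $|\tau|\le n^{1/12}$. By expansion this $\tau$ is unique and has size at most $2n^{1/15}$, so the relation is transitive. We write $\deg S$ for the least size of a set in the class of~$S$. A \emph{polynomial} is a real linear combination of monomials $x^S$, subject to
\[
x^Sx^T=x^{S+T},\qquad x^S=(-1)^{\beta(\tau)}x^{S'}\quad\text{for $S,S',\tau$ as above.}
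\]
We declare one monomial from each class to form an orthonormal basis. All degrees in this paper stay below $n^{1/16}$. In this range multiplication is well defined, multiplication by $x^T$ permutes basis elements up to sign, and $\ip{fu,v}=\ip{u,fv}$.

We also use \emph{vector polynomials}, whose coefficients lie in a real Hilbert space. Their products and powers are tensor products. We write $|f|^2$ for the sum of the squares of the coordinates of~$f$, so that $\|f\|^2=\ip{|f|^2,1}$. If $\deg f\le t$, then the norms of the coefficients of $f$ sum to at most $n^t\|f\|$, and hence
\begin{equation}\label{eq:crude}
\|fv\|\le n^t\|f\|\,\|v\| .
\end{equation}
We write $f\preceq f'$ if $f'-f$ is a sum of squares. Note that $|f|^2\preceq|f'|^2$ implies $\|fv\|\le\|f'v\|$ for all~$v$. A univariate polynomial that is non-negative on $[0,\infty)$ has the form $\sigma_0(y)+y\sigma_1(y)$ for sums of squares $\sigma_0,\sigma_1$. Any univariate inequality valid on $[0,\infty)$ therefore holds in the sense of $\preceq$ when a sum of squares is substituted for~$y$.

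\section{A Method for Proving Bounded-Depth Frege Lower Bounds}\label{sec:method}

Throughout this section we work with a fixed expanding system.

\subsection{Dampings}

A damping is a function on classes that vanishes in high degree and changes slowly, in a strong sense, when small sets are added to its argument.

\begin{definition}[Damping]\label{def:damping}
A \emph{$(w,C)$-damping} consists of a function $p$ from classes to $[0,1]$ and a function $\alpha$ from classes of degree at most $2w$ to a Hilbert space. We require that $p(\emptyset)=1$, that $p(S)=0$ when $\deg S>w^C$, and that the following conditions hold.
\begin{enumerate}
\item[(D1)] There are operators $a(T)$ and vectors $b(T)$, all of norm at most~$1$, such that $\alpha(T+T')=a(T)b(T')$ whenever $\deg T,\deg T'\le w$.
\item[(D2)] For $i=1,2$ there are operators $B_i(S)$ of norm at most $1/w$ such that for all $S$, and all $T,T'$ of degree at most~$w$,
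\[
\Bigl|\,p(S+T+T')^i-p(S)^i\bigl(1+\ip{\alpha(T),B_i(S)\alpha(T')}\bigr)\Bigr|\le n^{-100w}.
\]
\end{enumerate}
We call $w$ the \emph{scale} of the damping.
\end{definition}

The main technical result of this section is as follows.

\begin{theorem}\label{th:method}
Fix constants $k,d,C\ge1$ and $\eta>0$, and a Frege system. There is an $\epsilon>0$ with the following property. Suppose that an expanding system has a $(w,C)$-damping for every $w$ with $\log n\le w\le n^\eta$. Let $F$ be a set of clauses of width at most~$k$, each of which is a tautology or is implied by one of the equations. Then $F$ has no depth-$d$ refutation of size at most $2^{n^\epsilon}$.
\end{theorem}

We fix one damping for each scale. The lemmas below assume that all scales they mention are at most $n^\eta$, which we verify at the end of the section. Exponents hidden in $\poly(\cdot)$ depend only on~$C$.

\subsection{Proof Strategy}

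Suppose that the disjuncts of a formula are represented by almost Boolean polynomials $g_1,\dots,g_M$, and let $N=\sum_jg_j^2$. For large~$\lambda$, the negation of the formula should be represented by $1/(1+\lambda N)$. We therefore look for a polynomial $u$ of low degree with $(1+\lambda N)u\approx1$. By duality, this amounts to showing that $\ip{\psi,1}$ is small whenever the damped version of $(1+\lambda N)\psi$ is small.

We can only prove such an estimate for $\psi$ that avoid the rare events on which the $g_j$ misbehave. So we first construct polynomials that cut off rare events (Lemma~\ref{lem:cutoff}). We then show that the relevant events are rare (Lemma~\ref{lem:bounded}), and only after that do we treat disjunctions (Lemma~\ref{lem:or}).

\subsection{Some Properties of Dampings}

Given the damping of scale~$w$, we define linear maps on vector polynomials by
\[
Qx^S=p(S)x^S,\qquad \alpha(x^T)=\alpha(T)x^T,\qquad
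J_w(x^T)=\Bigl(\bigoplus_{t\ge0}2^{-t}\alpha(T)^{\otimes t}\Bigr)x^T ,
\]
the last two in degree at most~$w$. One can think of $\alpha(f)$ as the gradient of~$f$, and of $J_w(f)$ as the list of all its derivatives. We have $\|J_w(f)\|^2\le\frac43\|f\|^2$. Both $f$ and $\alpha(f)/2$ are components of $J_w(f)$. So is $\alpha(J_w(f))/2$, and hence
\begin{equation}\label{eq:stable}
\|Q\,\alpha(J_w(f))\,v\|\le2\,\|Q\,J_w(f)\,v\| .
\end{equation}
Here and below, $Q$ applies to the whole product to its right.

\begin{lemma}\label{lem:swap}
Let $f_j,f'_i$ be polynomials of degree at most $w$ and let $u_j,v_i$ be vector polynomials with a common coefficient space. Then
\begin{multline}\label{eq:swap}
\Bigl|\sum_{i,j}\ip{Qf'_iu_j,Qf_jv_i}-\Bigl\langle Q\sum_jf_ju_j,Q\sum_if'_iv_i\Bigr\rangle\Bigr|\\
\le\frac1w\Bigl\|Q\sum_j\alpha(f_j)u_j\Bigr\|\,\Bigl\|Q\sum_i\alpha(f'_i)v_i\Bigr\|
+n^{-98w}\sum_{i,j}\|f_j\|\|u_j\|\|f'_i\|\|v_i\| .
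\end{multline}
Moreover, for vector polynomials $f,v$ with $\deg f\le w$,
\begin{equation}\label{eq:commute}
\|fQv-Qfv\|\le\tfrac1w\|Q\alpha(f)v\|+n^{-99w}\|f\|\|v\| .
\end{equation}
\end{lemma}

\begin{proof}
Let $u_S$ denote the coefficient of the class $S$ in~$u$. Multiplication by $x^{T+T'}$ is a signed permutation, so
\[
\ip{Qx^{T'}u,Qx^Tv}=\sum_Sp(S+T+T')^2\,\ip{(x^Tu)_S,(x^{T'}v)_S}.
\]
Substitute (D2) with exponent~$2$, and sum over $i,j$ and over the monomials $x^T$ of $f_j$ and $x^{T'}$ of~$f'_i$. The term $p(S)^2$ yields the second inner product in~\eqref{eq:swap}. The term containing $B_2(S)$ is bounded by Cauchy--Schwarz, and the additive error by summing coefficients as for~\eqref{eq:crude}. For~\eqref{eq:commute}, note that $(x^TQv)_S=p(S+T)(x^Tv)_S$ and use (D2) with exponent~$1$ and $T'=\emptyset$.
\end{proof}

For a vector polynomial $f$ and an integer $s\ge1$, we let $\|v\|_{f,s}=\|(1+|f|^2)^sv\|$. This norm dominates $\|f^rv\|$ for $0\le r\le2s$. The next lemma provides polynomials that are close to~$1$ but are very small where $f$ is large.

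\begin{lemma}[Cutoffs]\label{lem:cutoff}
Let $f$ be a vector polynomial with $\deg f\le D$ and $\|f\|\le1$, where $D\ge1$. Let $w_1\ge\max\{sD,\log n\}$ and $w_2=2w_1^C$. There are polynomials $\omega_1,\omega_2$ with $\deg\omega_i\le w_i^C$ such that
\begin{enumerate}
\item[(i)] $\|1-\omega_i\|\le2s\|f\|+n^{-30w_i}$;
\item[(ii)] $\|\omega_iv\|_{f,s}\le2\|v\|$ for all vector polynomials $v$ of degree at most $w_i$;
\item[(iii)] $\|(\omega_1-\omega_2)v\|_{f,s}\le n^{-30w_1}\|v\|$ for all vector polynomials $v$ of degree at most $w_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z=J_{w_1}(J_{w_2}(f))$ and $\Phi=|z|^2$. Then $|f|^2\preceq\Phi$ and $\|z\|^2\le2\|f\|^2$. The maps $J_{w_1}$ and $J_{w_2}$ commute up to a reordering of coordinates. Thus \eqref{eq:stable} gives $\|Q\alpha(z)v\|\le2\|Qzv\|$ at both scales.

Fix $w\in\{w_1,w_2\}$ and $t\in\{1,\dots,s\}$. Choose $u_t$ of degree at most $w^C$ so as to minimize the norm of $\psi=1-(1+t\Phi)u_t$. Then $(1+t\Phi)\psi$ is orthogonal to all polynomials of degree at most~$w^C$. This implies
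\[
Q(1+t\Phi)\psi=0\qquad\text{and}\qquad\|\psi\|^2=\ip{\psi,1}\le\|Q\psi\| .
\]
For each coordinate $z_l$ of~$z$, apply~\eqref{eq:swap} with the single terms $f_1=z_l$, $u_1=\psi$, $f'_1=1$, and $v_1=z_l\psi$. Summing over $l$ and using Cauchy--Schwarz, we get
\[
\ip{Q\psi,Q\Phi\psi}\ge(1-2/w)\|Qz\psi\|^2-2n^{-97w}\|\psi\|^2 .
\]
Hence $0=\ip{Q\psi,Q(1+t\Phi)\psi}\ge\|Q\psi\|^2-n^{-96w}\|\psi\|^2$, and so $\|\psi\|\le n^{-48w}$.

Now let $G=\prod_{t=1}^s(1+t\Phi)$. The partial fraction expansion $1/G=\sum_tc_t/(1+t\Phi)$ has coefficients $c_t=\prod_{l\ne t}t/(t-l)$, so $\sum_t|c_t|\le s^s$. Put $\omega=\sum_tc_tu_t$. By~\eqref{eq:crude},
\[
\|G\omega-1\|\le s^s(1+2sn^{2D})^s\,n^{-48w}\le n^{-40w}.
\]
We let $\omega_i$ be this polynomial for $w=w_i$. Since $\|v\|_{f,s}\le\|Gv\|$, and $G$ is the same at both scales, (ii) and (iii) follow from~\eqref{eq:crude}.

For real $\Phi\ge0$ we have $0\le1-1/G\le\min\{1,s^2\Phi\}$. It follows that $(G-1)^2\preceq s^2\Phi G^2$, and so $\|(G-1)\omega\|\le s\|zG\omega\|\le2s\|f\|$. As $1-\omega=(G-1)\omega-(G\omega-1)$, this proves~(i).
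\end{proof}

Next we show that if a polynomial is bounded outside a rare event, then so are its derivatives. This is where condition (D1) is needed.

\begin{lemma}\label{lem:bounded}
There is an absolute constant $K\ge1$ such that for all $D\ge1$ and $h\ge\log n$ there is a $w_0=\poly(D,h)$ with the following property. Suppose that $g^2\preceq9+|r|^2$, where $g$ and the vector polynomial $r$ have degree at most $D$ and $\|r\|\le2^{-10h^2}$. Then for every $w\ge w_0$ there is a vector polynomial $e$ with $\deg e\le w_0$ and $\|e\|\le2^{-h}$ such that $|J_w(g)|^2\preceq K^2+|e|^2$.
\end{lemma}

\begin{proof}
Write $J=J_w(g)$ and note that $\|J\|\le5$. Let $\omega_1,\omega_2$ be the cutoffs for $2^{-4h}J$ with $s=h$ and $w_1=2h^2D$, and put $D_1=w_2^C+w_1$. Let $\omega$ be the first cutoff for $r$ with $s=1$ and scale~$D_1$, and put $w_0=D+D_1^C$. None of these degree bounds depends on~$w$.

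By the assumption on~$g$, we have $\|g(1-\omega)\|=O(2^{-10h^2})$, and $\|g\omega v\|=O(\|v\|)$ whenever $\deg v\le D_1$. We claim that for vector polynomials $v,v'$ of degree at most $D_1$,
\begin{equation}\label{eq:weak}
\ip{Jv,v'}\le O(\|v\|\|v'\|)+O(2^{-10h^2})\,\|vv'\| .
\end{equation}
To see this, split $J=J_w(g\omega)+J_w(g(1-\omega))$. The second part contributes at most the last term, by Cauchy--Schwarz. For the first part, (D1) gives
\[
\bigoplus_t2^{-t}\alpha(S+S')^{\otimes t}=\tilde a(S)\tilde b(S'),
\]
where $\tilde a=\bigoplus_ta^{\otimes t}$ has norm at most $1$ and $\tilde b=\bigoplus_t2^{-t}b^{\otimes t}$ has norm at most~$2$. Therefore
\[
\ip{J_w(g\omega)v,v'}=\Bigl\langle g\omega\sum_{S'}\bigl(\tilde b(S')\otimes v_{S'}\bigr)x^{S'},\ \sum_S\bigl(\tilde a(S)^*\otimes I\bigr)v'_S\,x^S\Bigr\rangle=O(\|v\|\|v'\|),
\]
which proves the claim.

Let $a_t=\|\omega_1J^t\|$. For $0\le t<h$ we apply~\eqref{eq:weak} to $v=\omega_1J^t$ and $v'=\omega_2J^{t+1}$. By Lemma~\ref{lem:cutoff},
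\[
\|vv'\|\le2\|\omega_1J^{2t+1}\|\le4\cdot2^{8h^2}
\qquad\text{and}\qquad
\|v'-\omega_1J^{t+1}\|\le2^{-h^2}.
\]
We obtain $a_{t+1}^2\le O(a_t(a_{t+1}+1))+a_{t+1}+1$, and so $a_{t+1}=O(a_t+1)$. Hence $a_h\le K_0^h$ for an absolute constant~$K_0\ge1$.

Next we apply~\eqref{eq:weak} to $v=1-\omega_1$ and $v'=(1-\omega_2)J$. Here $\|v'\|$ and $\|vv'\|$ are $O(1)$, and in the same way we get $\|(1-\omega_1)J\|^2=O(\|1-\omega_1\|+2^{-h^2})=O(h2^{-4h})$.

Let $K_1=4K_0$. Using the inequality $y\le1+y^h$ with $y=|J|^2/K_1^2$, we find that
\begin{align*}
|J|^2&\preceq2|\omega_1J|^2+2|(1-\omega_1)J|^2\\
&\preceq4K_1^2+4K_1^2(1-\omega_1)^2+2K_1^2\,|K_1^{-h}\omega_1J^h|^2+2|(1-\omega_1)J|^2 .
\end{align*}
The last three terms form $|e|^2$ for a vector polynomial $e$ of norm at most $2^{-h}$.
\end{proof}

\subsection{Approximating a Disjunction}

We can now carry out the inductive step. The important point is that the degree depends only polylogarithmically on the fan-in and on the inverse of the error.

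\begin{lemma}\label{lem:or}
Let $h\ge\log n$, $M\le2^h$, and $\lambda=2^h$. Let $g_1,\dots,g_M$ and the vector polynomial $e$ have degree at most~$D$. Suppose that $\|e\|\le2^{-h^7}$ and that for all~$j$,
\[
g_j^2\preceq9+|e|^2,\qquad(g_j^2-g_j)^2\preceq2^{-2h^7}(1+|e|^2)^h .
\]
Then for $N=\sum_jg_j^2$ there is a polynomial $u$ of degree $\poly(D,h)$ with $\|(1+\lambda N)u-1\|\le2^{-h}$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:bounded} with $h^3$ in place of~$h$. We get a scale $w=\poly(D,h)$ with $w\ge h^3$, and vector polynomials $e_j$ with $\|e_j\|\le2^{-h^3}$, such that $J_j=J_w(g_j)$ satisfies $|J_j|^2\preceq K^2+|e_j|^2$. Let $f$ be the concatenation of $e$ and of
\[
2^{-3h}\bigl(J_j,\ 2^{h^3}e_j,\ 2^{h^3}\alpha(e_j)\bigr),\qquad j=1,\dots,M.
\]
Then $\|f\|\le2^{-2h}$. Write $\|\cdot\|_*=\|\cdot\|_{f,2h}$. Our main task is to prove that every polynomial $\psi$ satisfies
\begin{equation}\label{eq:apriori}
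|\ip{\psi,1}|\le2\|Q(1+\lambda N)\psi\|+2^{-\Omega(h^3)}\|\psi\|_* .
\end{equation}

Assume $\|\psi\|_*=1$, and write $\lesssim$ for an inequality that holds up to an additive $2^{-\Omega(h^3)}$. Let $v$ be the product of $\psi$ and at most $2h$ factors of the form $J_j$ or~$g_j$. By the choice of~$f$, we have $\|v\|\le2^{O(h^2)}$, and the norms of $e_jv$, $\alpha(e_j)v$, and $(g_j^2-g_j)v$ are all $\lesssim0$. All quantities below are at most $2^{O(h^2)}$. We may therefore add and multiply inequalities with $\lesssim$, and ignore the additive errors in Lemma~\ref{lem:swap}.

For $v$ as above, \eqref{eq:commute} shows that $\|e_jQv\|\lesssim0$, and hence $\|J_jQv\|\lesssim K\|Qv\|$. By~\eqref{eq:commute} and~\eqref{eq:stable} we also have $\|QJ_jv\|\lesssim\|J_jQv\|+(2/w)\|QJ_jv\|$. Thus
\begin{equation}\label{eq:single}
\|Qg_jv\|\le\|QJ_jv\|\lesssim2K\|Qv\| .
\end{equation}
We need a similar bound for a sum over~$j$, without losing a factor~$M$. Define
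\[
m_t=\Bigl\|Q\sum_jJ_j^{\,t}g_j\psi\Bigr\|,\qquad A=\sum_{i,j}\|Qg_ig_j\psi\|^2 .
\]
For $0\le t<h$, apply~\eqref{eq:swap} with $f_j=f'_j=g_j$ and $u_j=v_j=J_j^{\,t}g_j\psi$. Since $\|g_ju_j-u_j\|\lesssim0$, this gives
\[
\Bigl|\sum_{i,j}\ip{QJ_j^{\,t}g_ig_j\psi,\ QJ_i^{\,t}g_ig_j\psi}-m_t^2\Bigr|\lesssim\frac4w\,m_{t+1}^2 .
\]
For $t=0$ the sum equals~$A$. For general $t$ we can bound its terms by~\eqref{eq:single}. Hence
\[
A\lesssim m_0^2+\frac4wm_1^2,\qquad m_t^2\lesssim(2K)^{2t}A+\frac4wm_{t+1}^2 .
\]
Iterate the second inequality for $t=1,\dots,h-1$, and finish with the bound $m_h\lesssim M(2K)^{h+1}\|Q\psi\|$ from~\eqref{eq:single}. As $w$ exceeds any constant, this yields $m_1^2\lesssim8K^2A+2^{-7h}\|Q\psi\|^2$. Combining this with the first inequality and with $m_0\lesssim\|QN\psi\|$, we get
\[
m_1\lesssim4K\|QN\psi\|+2^{-3h}\|Q\psi\| .
\]

Now apply~\eqref{eq:swap} with the single term $f_1=1$, $u_1=\psi$, and with $f'_i=g_i$, $v_i=g_i\psi$. The double sum is $\sum_i\|Qg_i\psi\|^2\ge0$, and so $-\ip{Q\psi,QN\psi}\lesssim(2/w)\|Q\psi\|m_1$. With $y_0=\|Q\psi\|$ and $y_1=\lambda\|QN\psi\|$, we conclude that
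\[
\|Q(1+\lambda N)\psi\|^2\gtrsim y_0^2+y_1^2-\frac4w\,y_0(4Ky_1+y_0)\ge\frac{y_0^2}{4}.
\]
Since $|\ip{\psi,1}|\le y_0$, this proves~\eqref{eq:apriori}.

It remains to construct~$u$. We work in the space of polynomials up to a degree $\poly(D,h)$ that is large enough to contain the test polynomial used below. By the Hahn--Banach theorem, a functional bounded by the sum of two seminorms is a sum of two functionals, each bounded by one of them. So \eqref{eq:apriori} gives a polynomial $u_0$ with $\|u_0\|\le2$ such that $\rho=1-(1+\lambda N)Qu_0$ satisfies
\[
|\ip{\rho,\psi}|\le2^{-\Omega(h^3)}\|\psi\|_*
\]
for all $\psi$ in this space. Note that $\deg\rho\le w^C+2D$ and $\|\rho\|\le n^{O(D+h)}$.

Let $\omega_1,\omega_2$ be the cutoffs for $f$ with $s=2h$, where $w_1=\poly(D,h)$ is so large that $w_1\ge\deg\rho$ and $n^{w_1}\ge\|\rho\|$. Testing with $\psi=\omega_2\omega_1\rho$, we obtain
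\[
\|\omega_1\rho\|^2=\ip{\rho,\omega_2\omega_1\rho}+\ip{(\omega_1-\omega_2)\rho,\omega_1\rho}\le2^{-\Omega(h^3)}\|\omega_1\rho\| .
\]
Put $u=\omega_1\cdot(Qu_0)$. Then $1-(1+\lambda N)u=(1-\omega_1)+\omega_1\rho$ has norm at most $2^{-h}$.
\end{proof}

\subsection{Completing the Proof}

\begin{proof}[Proof of Theorem~\ref{th:method}]
Suppose that $L_1,\dots,L_m$ is a depth-$d$ refutation of size at most $2^{n^\epsilon}$, without repeated lines. To prevent errors from doubling at each inference, we use the formulas $P_0=0$ and $P_t=P_{t-1}\lor\neg L_t$, as in the translation to tree-like proofs in~\cite{Kra94}. Let $M=O(2^{n^\epsilon})$ be the number of subformulas of $P_m$. They all have depth at most $d+1$. Set $H_{d+1}=\lceil3\log M+\log n\rceil$ and $H_{\ell-1}=(4H_\ell)^7$.

We maintain a vector polynomial $e$ that records all errors. We write $f\ll a$ if $f^2\preceq a^2(1+|e|^2)^s$, where $s$ is bounded by a constant depending on $k$, $d$, and the Frege system. If $f_j\ll a_j$ for all~$j$, then $\sum_jf_j\ll\sum_ja_j$ with the same~$s$, by Cauchy--Schwarz. Also $f_1f_2\ll a_1a_2$, with the exponents added. These relations are preserved when coordinates are appended to~$e$.

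In stages $\ell=0,\dots,d+1$, we assign a polynomial $g_\varphi$ to every subformula $\varphi$ of depth~$\ell$. We write $u_\varphi=1-g_\varphi$ and always set $g_{\neg\varphi}=u_\varphi$. After stage $\ell$ we will have $\|e\|\le2^{-H_\ell}$. In addition, every $\varphi$ treated so far, with disjuncts $\varphi_j$, will satisfy
\begin{equation}\label{eq:inv}
g_\varphi^2,\,u_\varphi^2\preceq9+|e|^2,\qquad
g_\varphi u_\varphi,\ \ g_{\varphi_j}u_\varphi,\ \ g_\varphi-\sum_jg_{\varphi_j}v_j\ \ll\ 2^{-H_\ell}
\end{equation}
for some polynomials $v_j\ll2$.

In stage $0$ the vector $e$ is empty, variable $i$ is assigned $(1-x^{\{i\}})/2$, and constants are assigned themselves. In stage $\ell\ge1$, let $H=H_\ell$, $h=4H$, and $\lambda=2^h$. For each disjunction $\varphi$ of depth~$\ell$, apply Lemma~\ref{lem:or} to the polynomials $g_j=g_{\varphi_j}$ and let $u_\varphi=u$. Then append to $e$ the scaled residuals $2^{2H}r$ of all these disjunctions, where $r=(1+\lambda N)u-1$. Now $\|e\|\le2^{-H}$ and $r\ll2^{-2H}$.

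Put $v_j=\lambda g_j^2u$. Both $u^2$ and $v_j^2$ are $\preceq(1+\lambda N)^2u^2=(1+r)^2$. This gives $u,v_j\ll2$ and the first part of~\eqref{eq:inv}. The rest follows from $g_\varphi=\lambda Nu-r$ and
\begin{align*}
g_ju&=v_j/\lambda-(g_j^2-g_j)u\ll4/\lambda,\\
g_\varphi u&=\lambda\sum_j(g_ju)^2-ru\ll16M/\lambda+2^{1-2H},\\
g_\varphi-\sum_jg_jv_j&=\lambda\sum_jg_j(g_j-g_j^2)u-r\ll6M\lambda2^{-h^7}+2^{-2H}.
\end{align*}
Each stage raises degrees polynomially. Thus all degrees and scales are at most $H_{d+1}^{2^{O(d)}}$, which is below $\min\{n^\eta,n^{1/16}\}$ if $\epsilon$ is small enough.

After the last stage, write $f\approx f'$ if $f-f'\ll O(M2^{-H_{d+1}})$. If $\varphi=\varphi'\lor\varphi''$, then \eqref{eq:inv} gives $u_\varphi g_{\varphi'}\approx0$, $u_\varphi g_{\varphi''}\approx0$, and $g_\varphi u_{\varphi'}u_{\varphi''}\approx0$. Hence
\[
u_\varphi\approx u_\varphi u_{\varphi'}u_{\varphi''}\approx u_{\varphi'}u_{\varphi''},
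\]
so the assignment respects the connectives up to~$\approx$. A polynomial that vanishes on Boolean inputs lies in the ideal generated by the polynomials $y^2-y$. Since the rules are sound and have constant size, it follows that $u_{L_t}\prod_ig_{L_i}\approx0$ whenever $L_t$ is inferred from premises~$L_i$. If $L_t$ is a clause of~$F$, then $u_{L_t}\approx0$, because the indicator of the falsifying assignments of the clause is zero as a polynomial in the sense of Section~\ref{sec:prelim}.

For $i<t$ the formula $\neg L_i$ is a disjunct of $P_{t-1}$, so $u_{P_{t-1}}g_{L_i}\approx u_{P_{t-1}}$. By the previous paragraph $u_{P_{t-1}}u_{L_t}\approx0$, and therefore
\[
u_{P_t}\approx u_{P_{t-1}}g_{L_t}\approx u_{P_{t-1}} .
\]
We have $u_{P_0}=1$, and $u_{P_m}\approx0$ because $g_{L_m}=0$. Summing over $t$ shows that $1\ll a$ for some $a=O(M^22^{-H_{d+1}})=o(1)$. Let $\omega$ be a cutoff for $e$ with a large enough constant~$s$. Then $1/2\le\|\omega\|\le a\|\omega\|_{e,s}\le2a$, which is a contradiction.
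\end{proof}

\section{Constructing Dampings for Sparse Systems}\label{sec:construct}

The \emph{incidence graph} of a system is the bipartite graph that joins each equation to its variables. We construct dampings under the following assumptions on this graph.

\begin{definition}[Sparse system]
A system over at most $n$ variables is \emph{$(k,\Delta,\gamma)$-sparse} if
\begin{enumerate}
\item[(S1)] every equation has between $k/2$ and $k$ variables, and every variable occurs in at most $2\Delta k$ equations;
\item[(S2)] the incidence graph has no cycle of length at most $\gamma\log n$;
\item[(S3)] every subgraph with $v\le n^{1/10}$ vertices has at most $v+v/(\gamma\log n)$ edges.
\end{enumerate}
\end{definition}

A sparse system is expanding. Indeed, if $t\le n^{1/11}$ equations have $m$ variable occurrences in total, then by (S3) they contain at least $m-2t$ distinct variables. At least $m-4t\ge t$ of these occur exactly once, provided that $k\ge10$.

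\begin{theorem}\label{th:damping}
There are absolute constants $\epsilon_0>0$, $k_0$, and $C$ such that for all $k\ge k_0$, $1\le\Delta\le k^{\epsilon_0}$, and $\gamma>0$ there is an $\eta>0$ for which every $(k,\Delta,\gamma)$-sparse system has a $(w,C)$-damping whenever $\log n\le w\le n^\eta$.
\end{theorem}

\subsection{A Factorization Norm}

We consider functions $F(T_1,T_2,S,T_3,T_4)$ on a product of finite sets. We think of five \emph{parties}, where party $0$ holds $S$ and party $q\ge1$ holds~$T_q$. Let $\fac F$ be the infimum of $\prod_q\max\|M_q\|$ over all factorizations
\[
F=M_1(T_1)\,M_2(T_2)\,M_0(S)\,M_3(T_3)\,M_4(T_4)
\]
into matrices, where $M_1$ is a row, $M_4$ is a column, and $\|\cdot\|$ is the operator norm. Taking direct sums shows that $\fac\cdot$ is a norm. Taking tensor products shows that $\fac{FF'}\le\fac F\fac{F'}$.

\begin{lemma}\label{lem:fac}
Let $f_q$ be an array depending only on the input of party~$q$, and let $l_q$ be its largest possible $\ell_1$-norm.
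\begin{enumerate}
\item[(a)] If $F=\sum_{z}\prod_{q=0}^4f_q(z|_{I_q})$, where $z$ ranges over tuples indexed by $\bigcup_qI_q$, then $\fac F\le\prod_{q=0}^4l_q$.
\item[(b)] If $F=\sum_{z_1,\dots,z_4}c_S(z_1,\dots,z_4)\prod_{q=1}^4f_q(z_q)$, then $\fac F\le\max_S\|c_S\|_2\prod_{q=1}^4l_q$.
\item[(c)] Suppose in (b) that $c$ does not depend on $S$ and that $z_1,\dots,z_{q-1}$ each take only one value. Then $\|c\|_2$ can be replaced by $\max_{z_q}\|c(z_q,\cdot)\|_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), consider each index $v$ and each pair of parties whose sets $I_q$ contain~$v$. Give this pair a fresh random sign for every possible value of~$z_v$. Each party sums $f_q$ over its own copy of $z|_{I_q}$, multiplying each term by all its signs for these values. The result is a scalar of absolute value at most~$l_q$, and the expectation of the product of the five scalars is~$F$.

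For (b), the parties on the left form the row $f_1\otimes f_2$, those on the right form the column $f_3\otimes f_4$, and $M_0(S)=c_S$. For (c), party $q$ forms the row $\sum_{z_q}f_q(z_q)c(z_q,\cdot)$, and each later party contracts its own index.
\end{proof}

The following proposition gives a weight that dominates the degree and has increments of small norm. Its proof occupies the remaining subsections.

\begin{proposition}\label{prop:weight}
In the setting of Theorem~\ref{th:damping}, with $C\ge16$ a suitable absolute constant, let $E=w^C$. There is a function $W$ on sets of at most $2E$ variables, constant on equivalence classes, such that $W(\emptyset)=0$ and $W(S)\ge(\deg S)/4$, and such that
\[
F=W(S+T_1+T_2+T_3+T_4)-W(S),\qquad|S|\le E,\quad|T_q|\le w,
\]
satisfies $\fac F\le E^{3/4}$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{th:damping}]
Let $\theta=1/(10wE^{3/4})$. Put $p(S)=\exp(-\theta W(S))$ if $\deg S\le E$, and $p(S)=0$ otherwise. For $i=1,2$, submultiplicativity gives $\fac{\exp(-i\theta F)-1}<1/(4w)$. Hence
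\[
\exp(-i\theta F)-1=\ip{\alpha_i(T_1,T_2),\,M_0(S)\,\alpha'_i(T_3,T_4)},
\]
where $\|M_0(S)\|\le1/(4w)$, and where $\alpha_i$ and $\alpha'_i$ are each a contraction depending on one argument applied to a vector of norm at most $1$ depending on the other.

Project $\alpha_i$ orthogonally onto the span of all vectors $M_0(S)\alpha'_i(T_3,T_4)$. Then project $\alpha'_i$ onto the span of all vectors $M_0(S)^*\alpha_i(T_1,T_2)$. Both steps preserve the identity and the product form. A projected vector is determined by its inner products with the spanning vectors, and $W$ is constant on classes. So $\alpha_i$ now depends only on the class of $T_1+T_2$, and $\alpha'_i$ only on that of $T_3+T_4$.

The function $\alpha=\frac12(\alpha_1\oplus\alpha'_1\oplus\alpha_2\oplus\alpha'_2)$ satisfies (D1). Let $B_i(S)$ have $4M_0(S)$ as its only non-zero block, and let $B_i(S)=0$ if $\deg S>E$. Then (D2) holds with no error when both $S$ and $S+T+T'$ have degree at most~$E$. Otherwise both have degree at least $E/2$, and the error is at most $3\exp(-\theta E/8)\le n^{-100w}$.
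\end{proof}

We use the parameters
\[
\kappa=\lfloor k/24\rfloor,\qquad\nu=2\Delta k^2\le\kappa^3,\qquad R=\lceil C_0\log_\kappa E\rceil .
\]
Every variable shares an equation with at most $\nu$ other variables. The constants are chosen in the following order: first $C_0$, then $\epsilon_0$, $k_0$, and~$C$, and finally $\eta$. Constants in $O(\cdot)$ are absolute and do not depend on these choices. By taking $\eta$ small we may assume that $500(k+1)R\le\gamma\log n$, and that every quantity of the form $E^{O(1)}\nu^{O(R)}$ below is less than $n^{1/16}$.

\subsection{Some Properties of Sparse Systems}

A set $A$ of variables is \emph{closed} if, for every path in the incidence graph that joins two variables of $A$ and has at most $250R$ equations, all variables of these equations belong to~$A$.

\begin{lemma}\label{lem:closure}
Every set $S$ of at most $E^2$ variables is contained in a closed set of size $O(kR|S|)$.
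\end{lemma}

\begin{proof}
We grow a subgraph, starting from $S$ with no edges. If its set of variables is not closed, there is a path with at most $250R$ equations whose ends are variables of the subgraph and whose interior is disjoint from the subgraph. Add the equations of this path with all their edges and variables. This adds at most $250(k+1)R\le\frac12\gamma\log n$ vertices, and it adds more edges than vertices. After $t$ steps, (S3) gives $t-|S|\le|S|/(\gamma\log n)+t/2$. So the process stops within $3|S|$ steps.
\end{proof}

For each $S$ we fix one such set and call it the \emph{closure} of~$S$.

\begin{lemma}\label{lem:spectral}
Let $X$ be a set of at most $n^{1/11}$ variables. The $0/1$ matrix indicating which pairs of distinct variables in $X$ share an equation has operator norm at most $16\Delta k$.
\end{lemma}

\begin{proof}
Let $B$ be the incidence matrix between $X$ and the equations meeting~$X$. By (S3) and Hall's theorem, this bipartite graph has an orientation with all out-degrees at most~$2$. Split $B$ into two matrices according to the direction of the edges. The norm of a non-negative matrix is at most the geometric mean of its largest row sum and its largest column sum. Hence $\|B\|\le\sqrt{4\Delta k}+\sqrt{2k}\le4\sqrt{\Delta k}$. The matrix in the lemma is entrywise at most $BB^{\mathsf T}$.
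\end{proof}

\subsection{The Weight Function}

For every equation $c$ and every $i\in c$, fix eleven disjoint sets of $\kappa$ variables from $c\setminus\{i\}$. We call them the \emph{bunches} of $(i,c)$ of \emph{types} $1,\dots,11$.

For every variable $j$ we define a rooted tree whose nodes carry variables. The root carries~$j$, and its \emph{child equations} are all equations containing~$j$. For each of these equations $c$, the root has a single bunch of children, of type~$1$, carrying the variables in $c\setminus\{j\}$. Any other node, carrying a variable~$i$, was created by some equation. Its child equations are the remaining equations $c\ni i$, and for each of them it has the eleven bunches of $(i,c)$ as children.

We say that a node lies in a set $A$ if its variable does. By (S2), distinct nodes at distance at most $250R$ carry distinct variables. Moreover, for a closed set~$A$,
\begin{equation}\label{eq:convex}
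\text{if two nodes at distance at most $250R$ lie in $A$, then so do all nodes between them.}
\end{equation}

From every bunch of children we \emph{select} one node, uniformly and independently. A \emph{block} is a pair $b=(x,t)$, where $x$ is a node whose depth is a multiple of $R$ and $t$ is a type. Let $\Gamma(b)$ be the set of nodes reached from $x$ by between $1$ and $R$ steps to selected children of type~$t$. The \emph{frontier} $Z(b)$ consists of those reached in exactly $R$ steps. We put $\Gamma_t(b)=\bigcup_{y\in Z(b)}\Gamma(y,t)$, and $\Gamma_I(b)=\bigcup_{t\in I}\Gamma_t(b)$ for a set $I$ of types.

For a set $U$ of variables and a set $\Gamma$ of nodes, let $\chi_U(\Gamma)$ be $-1$ raised to the number of nodes of $\Gamma$ that lie in~$U$. Fix a large integer~$L$. We set $V_U(b)=1$ for blocks whose node has depth~$LR$. For the blocks above them we define
\[
Y_{U,t}(b)=\chi_U(\Gamma_t(b))\prod_{y\in Z(b)}V_U(y,t),\qquad
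V_U(b)=\mathrm{Maj}\bigl(Y_{U,1}(b),\dots,Y_{U,11}(b)\bigr).
\]
Let $b_0=(\text{root},1)$ and $\Gamma_0=\{\text{root}\}\cup\Gamma(b_0)$, and put
\[
X_j(U)=\chi_U(\Gamma_0)\,V_U(b_0),\qquad W_L(U)=\sum_j\bigl(1-\E X_j(U)\bigr)^2 .
\]
We let $W$ be the limit of a convergent subsequence of the functions $W_L$. Clearly $W(\emptyset)=0$.

The idea is that $\Gamma_0$ behaves like a solution of the homogeneous system except at its frontier. The factor $V_U(b_0)$ corrects for the frontier, and the majority votes prevent isolated far-away variables from having any effect. The next lemma makes the last point precise.

\begin{lemma}\label{lem:support}
Suppose that $U$ is contained in the union of five closed sets, and that no node of $Z(b)$ lies in any of them. Then $V_U(b)=1$.
\end{lemma}

\begin{proof}
We use induction from the bottom of the tree. If $Y_{U,t}(b)\ne1$, then $\Gamma_t(b)$ has a node in one of the closed sets. If this happens for six types, then two of these nodes, of different types, lie in the same closed set. They are at distance at most $4R$, and the path between them passes through $Z(b)$. This contradicts~\eqref{eq:convex}.
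\end{proof}

\begin{lemma}\label{lem:invariant}
On sets of size at most $2E$, the function $W$ is constant on classes and satisfies $W(S)\ge(\deg S)/4$.
\end{lemma}

\begin{proof}
Let $S'=S+\partial\tau$ with $|\tau|\le4E$. Let $A$ be the closure of the variables in $S$ and~$\tau$, so that $|A|\le E^2$. For a set $Z$ of nodes, let $\tau(Z)$ count the pairs consisting of a node in $Z$ and a child equation of that node belonging to~$\tau$. Each child equation has exactly one selected child of the type in question. Hence, for $b=(x,t)$,
\[
\chi_{\partial\tau}(\Gamma(b))=(-1)^{\tau(\{x\})+\tau(Z(b))}.
\]
Consider the identity $V_{S'}(b)=(-1)^{\tau(Z(b))}V_S(b)$. It holds if $Z(b)$ misses~$A$, by Lemma~\ref{lem:support}. Since majority is an odd function, it also holds for a block $b$ above depth $LR$ if it holds for all blocks $(y,t)$ with $y\in Z(b)$. For $b=b_0$ it implies $X_j(S')=X_j(S)$.

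So $X_j(S')\ne X_j(S)$ requires a sequence of blocks $b_0,\dots,b_L$, each starting in the frontier of the previous one, with a node $y_l\in Z(b_l)$ in $A$ for every~$l$. Given $y_l$, there are at most $|A|$ choices for $y_{l+1}$. The last $R$ steps leading to each $y_l$ must be selected. The probability is thus at most $(|A|\kappa^{-R})^{L+1}$, which tends to~$0$. This shows that $W(S')=W(S)$.

For the lower bound, Lemma~\ref{lem:support} gives $\Pr[V_S(b_0)\ne1]\le E^2\kappa^{-R}\le1/20$. So $\E X_j(S)$ is within $1/10$ of
\[
\E\chi_S(\Gamma_0)=(-1)^{|S\cap\{j\}|}\prod_{c\ni j}\mu_{j,c}.
\]
Here $\mu_{j,c}$ is the average over $i\in c\setminus\{j\}$ of a number in $[-1,1]$ that depends only on $i$, $c$, and~$S$, namely the expected contribution of a child carrying $i$ and created by~$c$, together with its descendants. Let $\mu_c$ be the average of these numbers over all $i\in c$. Then $|\mu_c-\mu_{j,c}|\le4/k$.

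Let $\tau=\{c:\mu_c<0\}$. We have $\mu_c=1$ unless $c$ is within $R$ steps of~$S$, so $|\tau|\le E\nu^{O(R)}$ and $S+\partial\tau$ is equivalent to~$S$. If $\E X_j(S)>1/2$, then the displayed expression exceeds $2/5$. In that case every $\mu_{j,c}$ has the sign of~$\mu_c$, and hence $j\notin S+\partial\tau$. Thus every $j\in S+\partial\tau$ contributes at least $1/4$ to $W_L(S)$.
\end{proof}

\subsection{Expanding the Increments}

It remains to bound $\fac F$. It suffices to do so with $W_L$ in place of~$W$, uniformly in~$L$. Let $A_0,\dots,A_4$ be the closures of $S,T_1,\dots,T_4$, and let $T=T_1+\dots+T_4$. By Lemma~\ref{lem:closure}, $|A_0|\le wE$ and $|A_q|\le w^2$ for $q\ge1$.

\paragraph{Diagrams.}
Write $\mathrm{Maj}(y)=\sum_Im_I\prod_{t\in I}y_t$, where $|m_I|\le1$. Put
\[
\sigma_I(b)=V_S(b)\prod_{t\in I}Y_{S,t}(b),\qquad\delta(b)=V_S(b)V_{S+T}(b)-1 .
\]
Then $\sum_Im_I\sigma_I(b)=1$. Using this and Lemma~\ref{lem:support}, we obtain
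\begin{align*}
1-X_j(S+T)&=1-X_j(S)\,\chi_T(\Gamma_0)\,(1+\delta(b_0)),\\
\delta(b)&=\mathbf 1\Bigl[Z(b)\text{ meets }\bigcup_qA_q\Bigr]\sum_Im_I\sigma_I(b)
\Bigl(\chi_T(\Gamma_I(b))\prod_{y\in Z(b),\,t\in I}\bigl(1+\delta(y,t)\bigr)-1\Bigr),
\end{align*}
with $\delta(b)=0$ at depth~$LR$. We expand the indicator by inclusion-exclusion and factor $\chi_T=\prod_q\chi_{T_q}$. We write each of the signs $X_j(S)$, $\sigma_I$, and $\chi_{T_q}$ as $1+(\text{sign}-1)$ and multiply out. What results is a sum of products of the following \emph{tests}, in which $\Gamma_*(b)=\Gamma_{\{1,\dots,11\}}(b)$.
\begin{center}
\begin{tabular}{lll}
test & owner & range\\\hline
$\mathbf 1[Z(b)\text{ meets }A_q]$ \ (a \emph{frontier test}) & $q\ge0$ & $Z(b)$\\
$\chi_{T_q}(\Gamma_I(b))-1$ & $q\ge1$ & $\Gamma_*(b)$\\
$\sigma_I(b)-1$ & $0$ & $\Gamma_*(b)$\\
$\chi_{T_q}(\Gamma_0)-1$ & $q\ge1$ & $\Gamma_0$\\
$X_j(S)-1$ & $0$ & $\Gamma_0$
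\end{tabular}
\end{center}
Every test has absolute value at most~$2$. It vanishes unless its range contains a node in the closure of its owner; for the tests of party~$0$ this uses Lemma~\ref{lem:support}.

A term of the expansion is described by a \emph{diagram}. This consists of a tree of distinct blocks, either empty or rooted at~$b_0$, a set $I$ for each block, and a non-empty set of tests. Every block has a frontier test, and every leaf block has a test with owner $q\ge1$. The term is the product of three things: the tests, the indicator that every block other than $b_0$ starts in the frontier of its parent, and a coefficient of absolute value at most~$1$.

To expand the square in $W_L$, we take two copies of the tree with independent selections and identify their roots. The terms in which all tests belong to party $0$ add up to $W_L(S)$. Thus $F$ is the sum, over all $j$ and all pairs of diagrams having some test with owner $q\ge1$, of the expected product of the two terms. Let $N$ be the total number of blocks in a pair. We call the pair \emph{large} if $N\ge200$, and \emph{small} otherwise.

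\paragraph{Marks and shapes.}
In a large pair we mark all tests. In a small pair we mark all tests with owner $q\ge1$, and at most one test of party~$0$, chosen as follows. If one of the two diagrams consists only of the test $X_j(S)-1$, we mark that test. Otherwise we mark one test of party~$0$, if there is any, averaging over the possible choices.

For each marked test, we split the term according to the first node of its range that lies in the closure of its owner, where nodes are ordered by their variables. We call this node the \emph{mark} of the test. The \emph{skeleton} is the union of the paths from the root to the marks. It contains the starting node of every block. The term vanishes unless all non-root nodes of the skeleton are selected, and if they are, then every block does start in the frontier of its parent.

The \emph{core} of party $q$ is the set of skeleton nodes joined to a mark of $q$ by a skeleton path lying entirely in~$A_q$. The \emph{view} of $q$ consists of the core and its neighbours in the skeleton. We split the term further according to the five cores.

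The \emph{shape} of a term is the isomorphism type of the skeleton, together with its division into two copies and its types, blocks, sets~$I$, tests, marks, and cores. An \emph{embedding} $z$ of a shape assigns variables to the skeleton nodes so that, in each copy, the children of every node belong to distinct bunches of the prescribed types. This condition at a node involves only the node and its neighbours. If the skeleton has $m$ edges, then it is selected with a probability $\mathrm{wt}(z)\le\kappa^{-m}$. The number $\kappa^m\mathrm{wt}(z)$ depends only on the root and its children.

The point of these definitions is that a party can evaluate its tests knowing only its view.

\begin{lemma}\label{lem:local}
Up to a scalar of absolute value at most~$1$, the total contribution of a shape to $F$ equals
\begin{equation}\label{eq:shape}
\E_\xi\sum_{\text{embeddings }z}\mathrm{wt}(z)\prod_{q=0}^4f_q(z).
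\end{equation}
Here the distribution of $\xi$ depends neither on $z$ nor on the inputs. The factor $f_q(z)$ depends only on $\xi$, $z$, and the input of party~$q$. It has absolute value $2^{O(N+1)}$ and vanishes unless $z$ maps the core of $q$ into~$A_q$. If all tests of $q$ are marked, then $f_q$ depends on $z$ only through its restriction to the view of~$q$.
\end{lemma}

\begin{proof}
Summing over embeddings counts each term once for every automorphism of the shape, and we absorb this number into the scalar.

We first describe the selections in a way that does not refer to~$z$. In each copy, give the bunches of the root one label, and give the bunches of the other nodes of depth less than $R$ a second label. For a node of depth in $[sR,(s+1)R)$ with $s\ge1$, let $x$ be its ancestor at depth $(s-1)R$, and let $t$ be the type of the first step from $x$ towards it. If $(x,t)$ is a block of the diagram, then label the bunches of the node by this block. All other bunches are unlabelled.

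Let $\xi$ be a table with one independent selection for each combination of a label, a variable, an equation, and a type. Distinct nodes whose bunches have the same label carry distinct variables. So the labelled selections can be read from~$\xi$. Conditioning on the skeleton being selected amounts to overriding the selections in those bunches that contain a skeleton node.

The ranges of all tests are determined by labelled bunches, so only tests of party $0$ depend on unlabelled ones. We let $f_q(z)$ be the product of the tests of $q$ and the indicator that its marks and its core are as prescribed, evaluated with these overrides. For $q=0$ we also average over the unlabelled bunches. This gives~\eqref{eq:shape}.

Now suppose that all tests of $q$ are marked. Whether the core is as prescribed can be read from the view, so assume that it is. Consider a test of~$q$, and let $\mathcal K$ be the connected component of its mark among all nodes of that copy of the tree that lie in~$A_q$. The top node of $\mathcal K$ is in the core, and its parent, if any, is in the view. So the party can reconstruct $\mathcal K$ from~$A_q$. It also knows which nodes of $\mathcal K$, and which of their children, belong to the skeleton. The path above $\mathcal K$ belongs to the skeleton, and the types and blocks on it are given by the shape. Hence the party knows the label and any override of every bunch of a node in~$\mathcal K$.

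By~\eqref{eq:convex}, all nodes of the range that lie in $A_q$ belong to~$\mathcal K$, so the party can list them. This determines the mark, the frontier tests, and the tests with owner $q\ge1$. The remaining tests also need recursive values $V_S(b')$, for blocks $b'$ whose frontier nodes in $A_0$ are known to belong to~$\mathcal K$. If there are no such nodes, then $V_S(b')=1$ by Lemma~\ref{lem:support}. Otherwise, by~\eqref{eq:convex}, all nodes of $\Gamma_*(b')$ that lie in $A_0$ belong to $\mathcal K$ as well, and the recursion can continue. Thus the test is determined by the selections at nodes of~$\mathcal K$. Different components have disjoint sets of bunches, so party $0$ can also compute the average over the unlabelled ones.
\end{proof}

Let us record two counting bounds. Cut the skeleton at its root, its branching nodes, its marks, and the starting nodes of its blocks. This leaves $O(N+1)$ descending segments, each of length at most~$2R$. A core meets each segment in at most two intervals. Types change only at depths divisible by~$R$, and the block to which a mark belongs starts at most $2R$ steps above it. Hence
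\begin{equation}\label{eq:shapes}
\text{there are $(2R)^{O(N+1)}$ shapes with $N$ blocks.}
\end{equation}
When $f_q$ depends only on the view, we regard it as a function on assignments to the view, equal to zero on those that are not restrictions of embeddings. By (S2), the image of an interval is determined by the images of its ends. Only $O(N+1)$ nodes of a view lie outside the core. Therefore
\begin{equation}\label{eq:views}
\|f_q\|_1\le(\nu+|A_q|)^{O(N+1)}.
\end{equation}

\subsection{Bounding the Terms}

For large pairs, the probability that the skeleton is selected is so small that a crude count suffices.

\begin{lemma}\label{lem:large}
If $C_0$ is large enough, then the large pairs contribute at most $1$ to $\fac F$.
\end{lemma}

\begin{proof}
Fix a shape and~$\xi$. Extend the view of each party by the nodes at most $2R$ steps above its marks, and by the skeleton neighbours of these nodes. Every block has a mark in its frontier, so every skeleton node is at most $2R$ steps above some mark. Hence the embedding condition at each node can be checked by some party. Likewise, some party can compute $\kappa^m\mathrm{wt}(z)\le1$. The sum in~\eqref{eq:shape} is therefore $\kappa^{-m}$ times a sum of the form in Lemma~\ref{lem:fac}(a). Here $m\ge RN$, since the paths from the blocks to their frontier marks have no edges in common for different blocks.

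We claim that a core has at most $2+N/120$ components. Cut each tree of blocks at every $120$th level, choosing the offset that gives the fewest pieces. This produces at most $2+N/120$ pieces, where we count the tests with range $\Gamma_0$ as part of the top piece. Marks belonging to the same piece are at distance at most $250R$. By~\eqref{eq:convex}, those with a common owner lie in one component of its core, which proves the claim.

The extension of a view adds one path of length at most $2R$ above each component, and $O(N)$ further nodes. So it multiplies the bound~\eqref{eq:views} by at most $\nu^{2R(2+N/120)+O(N)}$. By~\eqref{eq:shapes} and $\nu\le\kappa^3$, the shapes with $N$ blocks contribute at most
\[
E^{O(N)}\,\kappa^{-RN}\,\kappa^{30R(2+N/120)}\le\kappa^{R(60-N/2)},
\]
provided that $C_0$ is so large that the factor $E^{O(N)}$ is at most $\kappa^{RN/4}$. The sum over $N\ge200$ is at most~$1$.
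\end{proof}

For small pairs we cannot afford to let party $0$ pay a large power of~$E$. This is where the density needs to be a small power of~$k$.

\begin{lemma}\label{lem:small}
The small pairs contribute at most $w^{O(1)}(400\Delta)^{O(R)}\sqrt E$ to $\fac F$.
\end{lemma}

\begin{proof}
There are $w^{O(1)}$ small shapes by~\eqref{eq:shapes}, and each has $m=O(R)$ edges. Fix one of them and fix~$\xi$. Given assignments $z_1,\dots,z_4$ to the views of the parties $q\ge1$, let $c_S(z_1,\dots,z_4)$ be the sum of $\mathrm{wt}(z)f_0(z)$ over all embeddings $z$ extending them. The sum in~\eqref{eq:shape} now has the form in Lemma~\ref{lem:fac}(b), with $l_q\le w^{O(1)}$ by~\eqref{eq:views}.

Suppose first that party $0$ has a mark~$y$. Both diagrams have a mark, so every leaf of the skeleton, regarded as an unrooted tree, is a mark. Let $X$ be the set of variables within $m$ steps of~$A_0$. Let $\mathcal A$ be $1/\kappa$ times the matrix of Lemma~\ref{lem:spectral} for~$X$, so that $\|\mathcal A\|\le400\Delta$.

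Define an array $c'$, indexed by the images of the marks of the parties $q\ge1$, as the sum of $\prod_{uv}\mathcal A(z_u,z_v)$ over all maps $z$ from the skeleton to $X$ that have these images and satisfy $z_y\in A_0$. The product is over the edges of the skeleton. Summing $|c_S|$ over all coordinates other than these marks gives an array bounded by $O(c')$. Hence $\|c_S\|_2=O(\|c'\|_2)$.

Root the skeleton at~$y$. We can compute $c'$ from the indicator vector of $A_0$ by moving away from~$y$. At each node we apply the map $\mathbf e_i\mapsto\mathbf e_i\otimes\dots\otimes\mathbf e_i$ on standard basis vectors, with one factor for each outgoing edge, and one more if the node is a mark of a party $q\ge1$. Along each edge we apply~$\mathcal A$. Since every leaf is a mark, there is always at least one factor, so the maps at the nodes are isometries. Therefore $\|c'\|_2\le(400\Delta)^m\sqrt{|A_0|}$, and Lemma~\ref{lem:fac}(b) gives the bound.

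If party $0$ has no mark, then it has no test, and $c$ does not depend on~$S$. Let $q$ be the first party that has a mark, and fix~$z_q$. We repeat the argument with $y$ a mark of~$q$, and with the single variable $z_q(y)$ in place of~$A_0$. This gives $\|c(z_q,\cdot)\|_2=O((400\Delta)^m)$, and Lemma~\ref{lem:fac}(c) applies.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:weight}]
In view of Lemma~\ref{lem:invariant}, only the bound on $\fac F$ remains. Fix $C_0\ge3$ as required by Lemma~\ref{lem:large}. We have
\[
(400\Delta)^{O(R)}\le w\,E^{O(C_0)\log(400\Delta)/\log\kappa},
\]
which is at most $wE^{1/10}$ if $\epsilon_0$ is small enough and $k_0$ is large enough. By Lemmas~\ref{lem:large} and~\ref{lem:small}, $\fac F\le1+w^{O(1)}E^{3/5}$. This is at most $E^{3/4}$ when $C$ is a large enough absolute constant.
\end{proof}

\section{Applications}\label{sec:appl}

Theorems~\ref{th:method} and~\ref{th:damping} together give a lower bound for every sparse system with suitable parameters. A random system is not quite sparse, because it has some short cycles and some variables of high degree. These can be removed by a small restriction.

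\begin{lemma}\label{lem:random}
Let $k$ be a large enough constant and $1\le\Delta\le k$. There is a $\gamma>0$ such that asymptotically almost surely $\Delta n$ random $k$-sets have the following property. For all right-hand sides, some partial assignment satisfies every equation that it assigns completely and turns the remaining equations into a $(k,\Delta,\gamma)$-sparse system.
\end{lemma}

\begin{proof}
Any $m$ given edges are present in the incidence graph with probability at most $(k/n)^m$. Counting by spanning trees, the expected number of connected subgraphs with $v$ vertices and $v+t$ edges is at most
\[
\bigl(\mathrm e(1+\Delta)k\bigr)^v\,v^2\,(kv^2/n)^t .
\]
If $v\le n^{1/10}$, $t>v/(\gamma\log n)$, and $\gamma$ is small enough, this is at most $n^{-t/2}$. So (S3) holds asymptotically almost surely.

The expected number of cycles of length $2l$ is at most $(\Delta k^2)^l$. For small $\gamma$ there are thus $o(n)$ variables on cycles of length at most $\gamma\log n$. A variable has degree above $2\Delta k$ with probability at most $\exp(-k/3)$, and the number of such variables is concentrated by Azuma's inequality. So asymptotically almost surely the set $X_0$ of variables of these two kinds has size at most $n/k^2$.

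Finally, the probability that some $t\le n/k^2$ equations contain fewer than $3kt/4$ variables is at most
\[
\sum_{1\le t\le n/k^2}\Bigl(\frac{\mathrm e\Delta n}{t}\,2^k\Bigl(\frac{2kt}{n}\Bigr)^{k/4}\Bigr)^t\le\sum_{1\le t\le n/k^2}(t/n)^t=o(1).
\]

Assume that all these properties hold. Start with $X=X_0$. As long as some equation has more than $k/2$, but not all, of its variables in~$X$, add its variables to~$X$. After $t\le n/k^2$ steps we have $3kt/4\le|X|\le|X_0|+kt/2$. So the process stops with $t\le4|X_0|/k$ and $|X|\le3n/k^2$.

It follows that fewer than $n/k^2$ equations lie entirely inside~$X$. Any $t\ge1$ of them contain more than $kt/2$ variables, and so some variable occurs in exactly one of these $t$ equations. Hence the equations inside $X$ are linearly independent and can be satisfied for any right-hand sides. After assigning $X$ accordingly, the remaining equations satisfy (S1), (S2), and (S3).
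\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Substitute the partial assignment from Lemma~\ref{lem:random} into a given refutation. This increases neither size nor depth. Each initial clause becomes a tautology or is implied by one equation of a sparse system. This system is expanding and has dampings by Theorem~\ref{th:damping}, so Theorem~\ref{th:method} applies.
\end{proof}

The argument only uses that each clause follows from one equation. It therefore extends to constraints that are not linear.

\begin{corollary}
Let $k\ge k_0$. Let $P$ be a predicate on $k$ bits that accepts all strings of odd parity and rejects at least a $k^{-\epsilon_0}$ fraction of all strings. Apply $P$ to $k^{\epsilon_0}n$ independent random tuples of literals over distinct variables. Asymptotically almost surely the canonical CNF encoding of these constraints is unsatisfiable and, for each constant~$d$, requires depth-$d$ Frege refutations of size $\exp(n^{\Omega(1)})$.
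\end{corollary}

\begin{proof}
The expected number of satisfying assignments is at most $2^n\exp(-n)$. Each constraint is implied by a parity equation over its variables, so the proof of Theorem~\ref{th:main} goes through unchanged.
\end{proof}

\section{Concluding Remarks}\label{sec:concl}

We have shown that random systems of parity equations of large constant arity require exponential-size Frege refutations at every constant depth. The argument has two independent parts. Theorem~\ref{th:method} reduces the lower bound to the existence of dampings, a property of the left-hand sides of the equations alone. Theorem~\ref{th:damping} verifies this property for sparse systems.

The main problem left open is that of random $k$-CNF formulas. It would be enough to construct dampings for random systems of density above $2^k\ln2$. The serious obstacle in our construction is the factor $(400\Delta)^{O(R)}$ in Lemma~\ref{lem:small}, which exceeds $E$ once $\Delta$ is a large enough power of~$k$. The same factor prevents us from handling small arities such as $k=3$. Do dampings exist in these cases, or is a more flexible notion needed?

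Our exponent $\epsilon$ decreases exponentially with the depth~$d$, whereas for Tseitin formulas an exponent $\Omega(1/d)$ is known~\cite{Has21}. Can the same be achieved here? Finally, our proof relies on positivity over the reals and says nothing about modular gates. It would be interesting to know whether random $k$-XOR formulas remain hard when counting gates modulo an odd prime are allowed.

\end{document}
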